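# Optimal Tree Cut Sparsifiers and Nearly Optimal Tree Flow Sparsifiers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every capacitated undirected graph on $n$ vertices has a single tree that approximates all of its cuts within a factor $O(\log n)$. Equivalently, it has a laminar congestion approximator of quality $O(\log n)$. This is optimal. We also give a deterministic polynomial-time algorithm that finds a single tree approximating all multicommodity flows within $O(\log n\log\log n)$. This improves the $O(\log^2 n\log\log n)$ bound of Harrelson, Hildrum and Rao (2003) and proves a conjecture of Bansal, Jambulapati and Saranurak. For graphs excluding a fixed minor we obtain flow quality $O(\log n)$, which is optimal already for planar graphs.

## 1. Introduction

Let $G=(V,E,c)$ be an undirected graph with $n\ge2$ vertices and nonnegative capacities. Write $c(S,S')$ for the capacity between disjoint sets, and $\delta(S)=c(S,V\setminus S)$.

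A *decomposition tree* is a rooted tree $T$ whose leaves are the vertices of $G$. If $V_x$ is the set of leaves below a node $x$, the edge from $x$ to its parent has capacity $\delta(V_x)$. Every multicommodity demand routable in $G$ is routable in $T$. There are two standard measures of how well the converse holds.

* $T$ has **flow quality** $q$ if every multicommodity demand routable in $T$ is routable in $G$ with congestion $q$. It is then a *tree flow sparsifier*.
* $T$ has **cut quality** $q$ if, for every $S\subseteq V$, the minimum cut of $T$ separating $S$ from $V\setminus S$ has capacity at most $q\,\delta(S)$. That capacity is always at least $\delta(S)$. It is then a *tree cut sparsifier*.

Flow quality $q$ implies cut quality $q$. By max-flow min-cut, cut quality $q$ says that the laminar family $\{V_x\}$ is a *congestion approximator*: every single-commodity demand $b$ with $|b(V_x)|\le\delta(V_x)$ for all $x$ is routable with congestion $q$.

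### Previous results

Räcke [Räc02] proved that flow quality $O(\log^3 n)$ is always possible. Polynomial-time constructions followed in [BKR03, HHR03]. The bound $O(\log^2n\log\log n)$ of Harrelson, Hildrum and Rao [HHR03] has remained the best known, even for existence. For cuts, Räcke and Shah [RS14] proved $O(\log n\log\log n)$ existentially and $O(\log^{1.5}n\log\log n)$ in polynomial time. The lower bound is $\Omega(\log n)$, already for cuts; see [HMR26]. Räcke [Räc08] attains $O(\log n)$ with a convex combination of polynomially many trees, but not with one tree.

Sherman [She13] made congestion approximators the basis of fast maximum-flow algorithms. This prompted fast constructions [RST14], including the bottom-up construction of Li, Rao and Wang [LRW25]. The best cut quality known in near-linear time is $O(\log^2n\log\log n)$ [HMR26, ADK26, Vau26].

Bansal, Jambulapati and Saranurak [BJS26] recently obtained flow-expander decompositions with overhead $\log^{1+o(1)}n$, which Anand [Ana26] improved to $O(\log n\log\log n)$. It is conjectured in [BJS26] that tree flow sparsifiers of quality $\log^{1+o(1)}n$ can be constructed in polynomial time.

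### New results

**Theorem 1.** Every graph has a decomposition tree of cut quality $O(\log n)$.

**Theorem 2.** A decomposition tree of flow quality $O(\log n\log\log n)$ can be computed in deterministic polynomial time.

**Theorem 3.** For graphs excluding a fixed minor, a decomposition tree of flow quality $O(\log n)$ can be computed in polynomial time.

| Guarantee | Previous best | This paper |
|---|---|---|
| Cuts, existence | $O(\log n\log\log n)$ [RS14] | $O(\log n)$, optimal |
| Cuts, polynomial time | $O(\log^{1.5}n\log\log n)$ [RS14] | $O(\log n\log\log n)$ |
| Flows, existence or polynomial time | $O(\log^2n\log\log n)$ [HHR03] | $O(\log n\log\log n)$ |
| Flows, planar graphs | $O(\log n\log\log n)$ [HHR03] | $O(\log n)$, optimal |

None of the quality bounds depends on the capacities. For running times, capacities are integers given in binary. Our algorithms are polynomial, not near-linear. For flows in general graphs, a factor $\log\log n$ remains between our bound and the lower bound.

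### Method

The top-down constructions above must control two things in each cluster: the edges cut inside it, and the boundary it inherits. Our main structural result, Theorem 6, shows that the inherited boundary can be ignored. Suppose a hierarchy has depth $L$, and the edges cut inside its clusters can be mixed with total congestion $q$. We convert it into a tree of quality $O(L+q)$.

The conversion mixes a boundary a fraction at a time, over several consecutive levels. A level that cuts much capacity can mix a correspondingly large fraction of the boundary, and this progress pays for the newly cut edges. We create a tree node when the fractions add up to one. As in [LRW25], the mixing may take place outside the cluster.

For cuts, minimum balanced partitions give $L,q=O(\log n)$ at once. For flows, we find a partition whose mixing puts congestion $O(h\log\log n)$ on a region where all parts shrink by a factor $2^{\Omega(h)}$, and constant congestion elsewhere. These costs telescope. Charging a cut to the logarithm of a size ratio goes back to Seymour [Sey95] and also drives [BKS24, BJS26, Ana26].

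## 2. Preliminaries

Metrics may have zero distances. For a metric $d$, a set $A\subseteq V$ and a function $g$ on $A$, put
$$\operatorname{vol}_d(A)=\sum_{uv\in E(G[A])}c(uv)\,d(u,v),\qquad \operatorname{TV}_A(g)=\sum_{uv\in E(G[A])}c(uv)\,|g(u)-g(v)|.$$
For $S\subseteq A$, let $\delta_A(S)=c(S,A\setminus S)$. The *capacity* of a partition of $A$ is the total capacity of the edges of $G[A]$ joining different parts. We write $a(S)=\sum_{v\in S}a(v)$ and $\langle a,g\rangle=\sum_v a(v)g(v)$. The function $a|_S$ equals $a$ on $S$ and zero elsewhere.

For a nonnegative measure $\sigma$ on $V$, let $d_\sigma(v)=\sum_u\sigma(u)d(u,v)$. The triangle inequality gives
$$\operatorname{TV}_A(d_\sigma)\le\sigma(V)\operatorname{vol}_d(A).\tag{1}$$
For probability distributions $\mu,\nu$, let $d(\mu,\nu)=\langle\mu,d_\nu\rangle$. This also satisfies the triangle inequality. In particular,
$$d(\mu,\nu)\le d_\mu(v)+d_\nu(v)\quad\text{for every }v.\tag{2}$$

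A *placement* of a decomposition tree assigns a distribution $\mu_x$ on $V$ to each node, with each leaf $v$ receiving the point mass at $v$. Its cost is
$$\operatorname{cost}_d(T)=\sum_{x\ne\text{root}}\delta(V_x)\,d(\mu_x,\mu_{\operatorname{parent}(x)}).$$
The *cut metric* of $S$ is $d(u,v)=|\mathbf 1_S(u)-\mathbf 1_S(v)|$.

**Lemma 4.** If $\operatorname{cost}_d(T)\le q\operatorname{vol}_d(V)$ for all metrics $d$, then $T$ has flow quality $q$. If this holds for all cut metrics, then $T$ has cut quality $q$.

*Proof.* Let the demand $D$ be routable in $T$. The triangle inequality along tree paths gives $\sum D(u,v)d(u,v)\le\operatorname{cost}_d(T)$. By linear programming duality, $D$ is routable in $G$ with congestion $q$ exactly when $\sum D(u,v)d(u,v)\le q\operatorname{vol}_d(V)$ for all metrics.

For the second claim, put each node $x$ on the side of $S$ independently with probability $\mu_x(S)$. The expected capacity of this tree cut is $\operatorname{cost}_d(T)$, where $d$ is the cut metric of $S$, and $\operatorname{vol}_d(V)=\delta(S)$. ∎

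For nonnegative weights $a,a'$ on $A$, write $a\preceq_\lambda a'$ (in $A$) if
$$\langle a,g\rangle\le\langle a',g\rangle+\lambda\operatorname{TV}_A(g)\quad\text{for all }g\ge0.$$
These relations can be scaled, added and chained. When they are added or chained, the parameters $\lambda$ add. For relations in disjoint subsets of $A$, the largest parameter suffices for the sum.

We have $a\preceq_\lambda a'$ whenever some flow $f$ in $G[A]$ has congestion at most $\lambda$ and net outflow at least $a(v)-a'(v)$ at every $v$. Indeed,
$$\langle a-a',g\rangle\le\sum_{uv}f(u,v)\,(g(u)-g(v))\le\lambda\operatorname{TV}_A(g).$$

## 3. A grouping lemma

Think of $b$ as supply and $\kappa$ as sink capacity. The next lemma partitions the vertices into groups, in each of which every vertex sends the same fraction of its supply to the sinks. The supply sent pays for the edges between groups. It also pays for the sinks in groups whose fraction is less than one.

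**Lemma 5.** Given $A\subseteq V$ and weights $b,\kappa\ge0$ on $A$, one can compute in polynomial time a partition of $A$ into groups and a function $\theta:A\to[0,1]$, constant on each group, such that
$$\theta b\preceq_4 4\kappa\qquad\text{and}\qquad z+\kappa^\circ\preceq_{15}6\,\theta b.\tag{3}$$
Here $z(v)$ is the capacity from $v$ to the other groups, and $\kappa^\circ=\kappa|_{\{\theta<1\}}$.

*Proof.* The procedure resembles expander trimming [SW19]. Add to $G[A]$ a sink $t$, joined to each $v$ by an edge of capacity $\kappa(v)$. We maintain a partition $A=Z\sqcup W$, initially with $Z=\emptyset$. We also maintain values $\theta<1$ on $Z$ and a flow $f$ on the edges incident to $Z$.

The *exits* of $S\subseteq W$ are its edges to $(W\setminus S)\cup\{t\}$. Their total capacity is
$$F(S)=c(S,W\setminus S)+\kappa(S).$$
Let $y(v)$ be the amount that $f$ delivers to $v\in W$. The invariants are:

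* **(I1)** $f$ has congestion at most 4 and net outflow $\theta(v)b(v)$ at each $v\in Z$.
* **(I2)** Each edge from $Z$ to $W\cup\{t\}$ carries at least its capacity, directed away from $Z$.
* **(I3)** $y(S)\le4F(S)$ for all $S\subseteq W$.

We use the following observation. Suppose $a\ge0$ and $a(S)\le\lambda F(S)$ for all $S\subseteq W$. By max-flow min-cut, we can *drain $a$ from* any $X\subseteq W$ with congestion $\lambda$. This means finding a flow on $G[X]$ and the exits of $X$ that has net outflow $a(v)$ at each $v\in X$ and uses exits only outwards.

Suppose moreover that $a(X)=\lambda F(X)$. Then every exit carries exactly $\lambda$ times its capacity. Let $F'$ be the function $F$ after $X$ is removed from $W$. For $S\subseteq W\setminus X$ we have $F(X\cup S)=F(X)-c(S,X)+F'(S)$, and therefore
$$a(S)+\lambda c(S,X)\le\lambda F'(S).\tag{4}$$

Repeat the following steps as long as one applies, giving priority to Step 1.

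**Step 1: some $S\subseteq W$ has $y(S)>F(S)$.** Let $X$ maximize $y(X)/F(X)$ over subsets of $W$ with $F(X)>0$. By (I3), the maximum $\lambda$ lies in $(1,4]$, and $y(S)\le\lambda F(S)$ for all $S\subseteq W$. Drain $y$ from $X$ with congestion $\lambda$ and add this flow to $f$. Set $\theta=0$ on $X$ and move $X$ to $Z$.

Invariants (I1) and (I2) are preserved. The new inflow to $S\subseteq W\setminus X$ is $y(S)+\lambda c(S,X)$, so (4) gives (I3).

**Step 2: Step 1 does not apply, and some $S\subseteq W$ has $b(S)>F(S)$.** Let $X$ minimize $F(X)/b(X)$ over subsets of $W$ with $b(X)>0$, and let $\tau<1$ be the minimum. Drain $\tau b$ from $X$ with congestion 1, which saturates all exits. Also drain $y$ from $X$ with congestion 1. Add both flows to $f$, set $\theta=\tau$ on $X$, and move $X$ to $Z$.

Each exit carries between one and two times its capacity, so (I1) and (I2) are preserved. Inequality (4) with $a=\tau b$ gives $c(S,X)\le F'(S)$. The new inflow to $S\subseteq W\setminus X$ is thus at most
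$$F(S)+2c(S,X)=F'(S)+3c(S,X)\le4F'(S),$$
which is (I3).

At termination set $\theta=1$ on $W$. Let $Z_1$ and $Z_2$ be the unions of the sets removed in Steps 1 and 2. The groups are $Z_1$, the final $W$, and each set removed in Step 2. Empty groups are discarded.

*The first relation.* At termination $y(S)+b(S)\le2F(S)$ for all $S\subseteq W$. Drain $y+b$ from $W$ with congestion 2. This flow uses no edge incident to $Z$. Together with $f$, it sends the supply $\theta b$ to $t$ with congestion at most 4. Restricting it to $G[A]$ gives $\theta b\preceq_4 4\kappa$.

*The second relation.* By (I2), $z\le y$ on $W$, and each $v\in Z$ sends at least $\kappa(v)$ to $t$. Also $\kappa^\circ=\kappa|_Z$. Reversing $f$ on $G[A]$ therefore gives
$$z|_W+\kappa^\circ\preceq_4\theta b.\tag{5}$$

Consider a group $X$ from Step 2, at the moment of its removal. Let $o(v)$ be the capacity of its exits at $v$. By (I2), $z\le y+o$ on $X$. Within $X$, the drain of $y$ gives $y\preceq_1 o$, and the reversed drain of $\tau b$ gives $o\preceq_1\tau b$. Hence $z\preceq_3 2\tau b$ in $X$. These groups are disjoint, so
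$$z|_{Z_2}\preceq_3 2\theta b.\tag{6}$$

Finally, saturating the edges leaving $Z_1$ shows that $z|_{Z_1}\preceq_1z|_{Z_2}+z|_W$. With (5) and (6),
$$z+\kappa^\circ\preceq_1 2z|_{Z_2}+2(z|_W+\kappa^\circ)\preceq_{14}6\,\theta b.$$

*Running time.* There are at most $|A|$ steps. Each ratio optimization is a standard parametric minimum-cut computation. After scaling the input to integers, each step multiplies the common denominator of the flow by $F(X)$ or $b(X)$. All bit lengths thus remain polynomial. ∎

## 4. From a hierarchy to a tree

A *hub hierarchy of depth $L$* consists of partitions $\mathcal D_0,\dots,\mathcal D_L$ of $V$, each refining the previous one. Here $\mathcal D_0=\{V\}$ and $\mathcal D_L$ consists of singletons. Every cluster $C\in\mathcal D_i$ with $i<L$ has a distribution $\rho_C$ on $V$, called its *hub*.

The *children* of $C$ are the clusters of $\mathcal D_{i+1}$ inside it. For $v\in C$, let $\pi_C(v)$ be the capacity from $v$ to the children of $C$ that do not contain $v$. Define
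$$\operatorname{hub}_d=\sum_{i<L}\ \sum_{C\in\mathcal D_i}\langle\pi_C,d_{\rho_C}\rangle.$$
Each edge is charged only at the level where it is first cut.

**Theorem 6.** From any hub hierarchy of depth $L$, one can compute in polynomial time a decomposition tree $T$ and a placement such that, for every metric $d$,
$$\operatorname{cost}_d(T)\le1600\,\big(L\operatorname{vol}_d(V)+\operatorname{hub}_d\big).$$

### Construction

Before round $i=0,\dots,L-1$, we have a partition of $V$ into *pieces* that refines $\mathcal D_i$. Each piece $A$ has an *owner*, which is an existing tree node. It also has a *history*, which is a nonnegative measure $\sigma$ on $V$ of mass $s<1$. Write $b_A(v)=c(v,V\setminus A)$ for $v\in A$.

Initially the only piece is $V$. Its history is zero and its owner is the root, which is placed arbitrarily.

In round $i$, process each piece $A$ as follows. Let $C\in\mathcal D_i$ contain $A$, and let $\rho=\rho_C$. For $v\in A$, let $\kappa(v)$ be the capacity from $v$ to vertices of $A$ in other children of $C$. Thus $\kappa\le\pi_C$ on $A$. Apply Lemma 5 to $A$ with weights $b_A/18$ and $\kappa$.

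The new pieces are the nonempty intersections $A'$ of a group $X$ with a child of $C$. The value $\theta$ of the group determines their owners and histories.

* **(a) $s+\theta<1$.** Each $A'\subseteq X$ keeps the owner of $A$ and gets history $\sigma+\theta\rho$.
* **(b) $\theta<1\le s+\theta$.** For each $A'\subseteq X$, create a child of the owner of $A$, placed at $(\sigma+\theta\rho)/(s+\theta)$. This node owns $A'$, whose history is zero.
* **(c) $\theta=1$.** Create one child of the owner of $A$ for the whole set $X$, placed at $\rho$. It owns all pieces $A'\subseteq X$, whose histories are zero.

After the last round every piece is a singleton. Attach it as a leaf to its owner. The leaves below each node are exactly the set for which that node was created. The construction takes polynomial time and does not depend on $d$.

### Analysis

Fix $d$. For a piece $A$ with history $\sigma$ of mass $s$, whose owner is placed at $\nu$, define
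$$g=d_\nu+4d_\sigma,\qquad\Psi(A)=(3-s)\langle b_A,g\rangle.$$
Let $\Gamma(A)$ be the cost of the tree edges created while processing $A$, plus the sum of $\Psi(A')$ over its new pieces. We claim that
$$\Gamma(A)\le\Psi(A)+1600\big(\operatorname{vol}_d(A)+\langle\kappa,d_\rho\rangle\big).\tag{7}$$

Put $\eta=z+\kappa^\circ$, and define a function on $A$ by the pointwise product
$$R=(3-s-\theta)\,(b_A+\eta)\,(g+4\theta d_\rho).$$
Its first factor lies in $[1,3]$. On every new piece, $b_{A'}\le b_A+z+\kappa$. In cases (a) and (b), the right side equals $b_A+\eta$.

In case (a), no edge is created, and $\Psi(A')\le R(A')$ by definition.

In case (b), let $\mu$ be the placement of the new node. Since $s+\theta\ge1$, we have $d_\mu\le d_\sigma+\theta d_\rho$. By (2), the new edge costs at most $\langle b_{A'},d_\nu+d_\mu\rangle$. Also $\Psi(A')=3\langle b_{A'},d_\mu\rangle$. Their sum is at most
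$$\langle b_{A'},d_\nu+4d_\mu\rangle\le\langle b_{A'},g+4\theta d_\rho\rangle\le R(A').$$

In case (c), the boundary weights of $X$ are $b_A+z$. With inner products taken over $X$, the new edge and the new potentials total at most
$$\langle b_A+z,\,d_\nu+d_\rho\rangle+3\langle b_A+z+\kappa,\,d_\rho\rangle\le R(X)+3\langle\kappa,d_\rho\rangle.$$

Summing over the groups and expanding $R$ gives
$$\Gamma(A)\le\Psi(A)+\big[3\langle\eta,g\rangle-\langle\theta b_A,g\rangle\big]+12\langle\theta b_A+\eta,d_\rho\rangle+3\langle\kappa,d_\rho\rangle.\tag{8}$$

With our scaling, (3) reads
$$\theta b_A\preceq_{72}72\kappa,\qquad\eta\preceq_{15}\tfrac13\theta b_A.$$
By (1), $\operatorname{TV}_A(g)\le5\operatorname{vol}_d(A)$ and $\operatorname{TV}_A(d_\rho)\le\operatorname{vol}_d(A)$. The bracket in (8) is therefore at most $225\operatorname{vol}_d(A)$. Furthermore,
$$\langle\theta b_A+\eta,d_\rho\rangle\le\tfrac43\langle\theta b_A,d_\rho\rangle+15\operatorname{vol}_d(A)\le96\langle\kappa,d_\rho\rangle+111\operatorname{vol}_d(A).$$
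Thus $\Gamma(A)\le\Psi(A)+1557\operatorname{vol}_d(A)+1155\langle\kappa,d_\rho\rangle$, which proves (7).

Sum (7) over all pieces and rounds. The initial potential is zero because $b_V=0$. The pieces in a round are disjoint, and $\kappa\le\pi_C$. The edge above a leaf $v$ costs $\delta(\{v\})\,d_\nu(v)$, which is at most the final potential $\Psi(\{v\})$. This proves Theorem 6. ∎

## 5. Cuts: proof of Theorem 1

We use the exchange argument familiar from [Räc02, BKR03, HHR03]. Starting with $V$, split each cluster $C$ with $|C|\ge2$ by a minimum-capacity partition into parts of size at most $|C|/2$. Singletons are carried to the next level unchanged. The depth is $L\le\log_2n$. Take $\rho_C=\pi_C/\pi_C(C)$, or any distribution if $\pi_C=0$.

Let $S\subseteq C$ have $|S|\le|C|/2$. Removing $S$ from all parts and making it a new part gives another feasible partition. By minimality, the cut edges with an endpoint in $S$ have capacity at most $\delta_C(S)$. Hence $\pi_C(S)\le2\delta_C(S)$.

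Given a cut metric $d$, let $S$ be its side within $C$ that has fewer vertices. If $\pi_C\ne0$, then
$$\langle\pi_C,d_{\rho_C}\rangle=\frac{2\pi_C(S)\,\pi_C(C\setminus S)}{\pi_C(C)}\le4\delta_C(S)=4\operatorname{vol}_d(C).$$
So $\operatorname{hub}_d\le4L\operatorname{vol}_d(V)$. Theorem 6 and Lemma 4 give cut quality at most $8000\log_2n$. ∎

## 6. Flows: proof of Theorem 2

We need the random partition of Călinescu, Karloff and Rabani [CKR01], and include its short analysis.

**Lemma 7.** Suppose every vertex of $B$ is within distance $r$ of a set $Y$, and let $a>0$. In deterministic polynomial time one can partition $B$ into possibly empty sets $P_y$, for $y\in Y$, such that every vertex of $P_y$ is within distance $r+a$ of $y$. The partition has capacity at most $(1+\ln|Y|)\operatorname{vol}_d(B)/a$.

*Proof.* Choose a uniform radius in $[r,r+a]$ and a uniform ordering of $Y$. Let $Y_v$ be the set of centers within that radius of $v$, and assign $v$ to the first center in $Y_v$. Given the radius, an edge $uv$ is cut with probability $|Y_u\triangle Y_v|/|Y_u\cup Y_v|$.

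Sort the centers by distance to $\{u,v\}$. The $j$th center lies in $Y_u\triangle Y_v$ with probability at most $d(u,v)/a$, and in that event $|Y_u\cup Y_v|\ge j$. Summing over $j$ proves the bound in expectation. To derandomize, try the polynomially many distinct radii and fix the ordering by conditional expectations. ∎

Call a partition of $C$ *balanced* if all its parts have size at most $\frac34|C|$.

**Lemma 8.** Let $C\subseteq V$ have size $N\ge2$, and let $K$ be the least positive integer with $(4/3)^{2^K}\ge N$. In deterministic polynomial time one can find a balanced partition $\mathcal Q$ of $C$, a union $U$ of its parts, a number $h\ge1$ and a distribution $\rho$ such that:

1. Every part inside $U$ has size at most $(3/4)^hN$.
2. If $\pi(v)$ is the capacity from $v$ to the other parts, then for every metric $d$,
$$\langle\pi,d_\rho\rangle\le\operatorname{vol}_d(C)+960\,Kh\operatorname{vol}_d(U).$$

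*Proof.* We use local search. A *configuration* consists of a set $U\subseteq C$ with $|U|>3N/4$, a number $h\in\{1,2,4,\dots,2^{K-1}\}$, and a partition $\mathcal P$ of $U$ into parts of size at most $(3/4)^hN$. Let $I$ be the capacity of $\mathcal P$. The potential of the configuration is
$$\Phi=4\delta_C(U)+I/h.$$
It determines the balanced partition $\mathcal Q=\mathcal P\cup\{C\setminus U\}$, of capacity $I+\delta_C(U)$. Empty parts are always discarded.

Start with $U=C$, $h=1$ and singleton parts. Whenever $\Phi=0$ we have $\pi=0$ and are done. Otherwise we either finish or make one of three moves: restart, shatter or peel.

**Restart.** If we encounter a balanced partition of $C$ with capacity at most $\Phi/2$, adopt it with $U=C$ and $h=1$. This at least halves the potential.

We apply this test to $\mathcal Q$, and to $\{S,C\setminus S\}$ for the sets $S$ constructed below. If no restart occurs, then
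$$I>\delta_C(U),\tag{9}$$
since otherwise $\mathcal Q$ has capacity at most $2\delta_C(U)\le\Phi/2$. Each tested set also satisfies
$$\delta_C(S)\le\Phi/2\quad\Longrightarrow\quad|S|<N/4\ \text{ or }\ |S|>3N/4.\tag{10}$$

**Stopping test.** Put $w=\pi|_U$, $\rho=w/w(U)$ and $\Lambda=480Kh$. By (9), $0<w(U)=2I+\delta_C(U)\le3I$. A linear program of polynomial size decides whether
$$\langle w,d_\rho\rangle\le\Lambda\operatorname{vol}_d(U)\quad\text{for all metrics }d\text{ on }U.\tag{11}$$

If (11) holds, stop. For any metric $d$ on $V$ and any edge $uv$ with $u\in U$ and $v\in C\setminus U$, we have $d_\rho(v)\le d_\rho(u)+d(u,v)$. Hence $\langle\pi,d_\rho\rangle\le2\langle w,d_\rho\rangle+\operatorname{vol}_d(C)$, which gives property 2.

Otherwise take a violating metric and scale it so that $d(\rho,\rho)=1$. Then
$$\operatorname{vol}_d(U)<w(U)/\Lambda\le3I/\Lambda.\tag{12}$$
Set
$$a=\frac1{8K},\qquad\varepsilon=\frac{\operatorname{vol}_d(U)}a<\frac I{20h}.$$
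Any $S\subseteq U$ with $\delta_U(S)\le2\varepsilon$ has $\delta_C(S)\le\delta_C(U)+2\varepsilon\le\Phi/2$. So (10) applies to such sets.

**Shatter.** For $Y\subseteq U$, write $B(Y,r)=\{v\in U:d(v,Y)\le r\}$, which is empty if $Y$ is empty. Run rounds $j=K-1,\dots,0$. At the start of round $j$ we have centers $Y$, a radius $r$ and the set $B=B(Y,r)$, satisfying
$$|Y|\le(4/3)^{2^{j+1}},\qquad r\le2a(K-1-j),\qquad|B|>3N/4,\qquad\delta_U(B)\le\varepsilon.$$
Initially these hold with $Y=U$ and $r=0$.

Apply Lemma 7 to $B$. The resulting partition has capacity at most
$$\big(1+2^{j+1}\ln(4/3)\big)\varepsilon\le2^{j+1}\varepsilon.$$
Let $Y'$ consist of the centers whose parts have more than $(3/4)^{2^j}N$ vertices. Then $|Y'|<(4/3)^{2^j}$.

By averaging, some $r'\in[r+a,r+2a]$ makes $B'=B(Y',r')$ satisfy $\delta_U(B')\le\varepsilon$. The set $B'$ contains all parts with centers in $Y'$. By (10) there are two cases.

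* If $|B'|>3N/4$, continue to the next round with $Y'$, $r'$ and $B'$.
* If $|B'|<N/4$, put $U'=B\setminus B'$. Then $|U'|>N/2$ and $\delta_U(U')\le2\varepsilon$, so (10) gives $|U'|>3N/4$.

In the second case, adopt the configuration consisting of $U'$, the value $h'=2^j$ and the parts $P_y\cap U'$. This ends the move. The new potential satisfies
$$\Phi'\le4\big(\delta_C(U)+2\varepsilon\big)+2\varepsilon\le\Phi-\frac I{2h}\le\Big(1-\frac1{10h}\Big)\Phi.\tag{13}$$
The last inequality uses $\Phi\le5I$, which follows from (9).

**Peel.** Suppose the first case occurs in all $K$ rounds. The final center set is nonempty and has fewer than $4/3$ elements, so it is a single vertex $y$. The final radius is at most $2aK=1/4$. Hence $|B(\{y\},1/4)|>3N/4$.

Let $g(v)=\max\{0,d(v,y)-1/4\}$. By (2),
$$1=d(\rho,\rho)\le2d_\rho(y)\le2\langle\rho,g\rangle+\tfrac12.$$
Together with (12), this gives
$$\langle w,g\rangle\ge\frac{w(U)}4>\frac\Lambda4\operatorname{TV}_U(g).$$
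Both sides are integrals over the level sets of $g$. So some $S=\{v:g(v)>\tau\}$ with $\tau\ge0$ satisfies
$$w(S)>\frac\Lambda4\delta_U(S)\ge8h\,\delta_U(S).$$

This set is nonempty and misses $B(\{y\},1/4)$. Deleting it from $U$ and from the parts of $\mathcal P$, with $h$ unchanged, therefore gives a configuration. Let $I_S$ be the capacity of the edges cut by $\mathcal P$ that touch $S$, and let $D_S=c(S,C\setminus U)$. Since $w(S)\le2I_S+D_S$,
$$\Phi'-\Phi=4\delta_U(S)-4D_S-\frac{I_S}h\le4\delta_U(S)-\frac{w(S)}{2h}<0.$$

**Termination.** Every move decreases $\Phi$, and there are finitely many configurations. For the running time, note that at most $N$ peels occur consecutively, since each shrinks $U$. Every other move multiplies $\Phi$ by at most $1-1/(10\cdot2^K)$, where $2^K=O(\log N)$. With integer capacities, a positive $\Phi$ is at least $2^{-K}$, and initially $\Phi$ is at most the total capacity. The number of moves is thus polynomial in the input length, as is the time for each move. ∎

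*Proof of Theorem 2.* Apply Lemma 8 recursively, starting from $V$. This gives a hub hierarchy of depth $L\le\log_{4/3}n$. Write $U_C$ and $h_C$ for the output at cluster $C$. In every call, $K=O(\log\log n)$.

Fix an edge $uv$. Whenever both endpoints lie in $U_C$, the cluster containing $u$ shrinks by a factor at least $(4/3)^{h_C}$. Therefore
$$\sum_{C:\ u,v\in U_C}h_C\le\log_{4/3}n.$$
Summing property 2 over all clusters gives
$$\operatorname{hub}_d\le O(\log n\log\log n)\operatorname{vol}_d(V)$$
for every metric $d$. Theorem 6 and Lemma 4 complete the proof. ∎

## 7. Excluded minors: proof of Theorem 3

We use the theorem of Klein, Plotkin and Rao [KPR93] in its standard weighted form. For every fixed excluded minor there is a constant $\beta\ge1$ with the following property. Given capacities $c$, edge lengths $\ell\ge0$ and $\Delta>0$, one can find in polynomial time a partition of capacity at most $\beta\sum_ec(e)\ell(e)/\Delta$ in which any two vertices of a part are at shortest-path distance at most $\Delta$.

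Run the local search of Lemma 8 with $h=1$ throughout and $\Lambda=32\beta$. Replace the shatter step by this theorem, applied to $G[U]$ with lengths $\ell(uv)=d(u,v)$ and $\Delta=1/4$. Shortest-path distances dominate $d$, so each part has $d$-diameter at most $1/4$. By (12), the partition has capacity at most $12\beta I/\Lambda\le I/2$.

If all parts have size at most $3N/4$, adopt this partition of $U$. Then $\Phi'\le\Phi-I/2\le0.9\,\Phi$. Otherwise some ball of radius $1/4$ has more than $3N/4$ vertices, and the peel step applies because $\Lambda/4\ge8$.

The search ends in polynomial time with $\langle\pi,d_\rho\rangle\le(1+64\beta)\operatorname{vol}_d(C)$ for all metrics. Recursion gives $\operatorname{hub}_d=O(\beta\log n)\operatorname{vol}_d(V)$. Now apply Theorem 6 and Lemma 4. ∎

## 8. Optimality

The $\Omega(\log n)$ lower bound is known; see [HMR26]. We include a short proof for the planar grid, which shows that both Theorem 1 and Theorem 3 are tight.

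**Proposition 9.** Every decomposition tree of the $\sqrt n\times\sqrt n$ grid with unit capacities has cut quality $q=\Omega(\log n)$.

*Proof.* For each horizontal or vertical straight cut of the grid, fix a minimum tree cut separating its two sides. Let $\ell_x$ count the tree cuts containing the edge above $x$. Then $\sum_x\ell_x\delta(V_x)\le2qn$, and the $\ell$-distance between two leaves is at least their grid distance.

Let $m_x=\min\{|V_x|,n-|V_x|\}$. Grid isoperimetry gives $\delta(V_x)=\Omega(\sqrt{m_x})$.

List the leaves cyclically in depth-first order as $v_1,\dots,v_n$. Fix a power of two $s<n$, and choose $j$ uniformly from $\{1,\dots,s\}$. A grid ball of radius $r\ge1$ has $O(r^2)$ vertices, so the expected distance from $v_i$ to $v_{i+j}$ is $\Omega(\sqrt s)$. Each $V_x$ is an interval in this order, so it separates at most $2\min\{m_x,s\}$ of the $n$ pairs $(v_i,v_{i+j})$. Consequently
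$$\sum_x\ell_x\frac{\min\{m_x,s\}}{\sqrt s}=\Omega(n).$$
Sum over the powers of two $s<n$. Since $\sum_s\min\{m,s\}/\sqrt s=O(\sqrt m)$, we obtain $\sum_x\ell_x\delta(V_x)=\Omega(n\log n)$. ∎

The only source of the factor $\log\log n$ in Theorem 2 is the number $K$ of rounds in the shatter step. The same factor appears in the best known flow-expander decomposition [Ana26]. We leave open whether it can be removed, and whether our bounds can be attained in near-linear time.
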